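\documentclass[12pt]{amsart}
\usepackage[left=2.8cm,top=2.8cm,right=2.8cm,bottom=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}
\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\DDbar}{\overline{\mathbb{D}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Cg}{\mathfrak{C}_{g}}
\newcommand{\Tg}{\mathfrak{T}_{g}}
\newcommand{\Tgm}{\mathfrak{T}_{g,m}}
\newcommand{\im}{\textup{i}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\wt}{\textup{wt}}
\newcommand{\Zzero}{Z^{(0)}}

\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}[section]

\title[Convergent Genus $g$ Virasoro Correlation Functions]{Convergent Genus $g$ Virasoro Correlation Functions for Unitary Vertex Operator Algebras}
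\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any simple unitary vertex operator algebra (VOA), we show that all genus $g$ correlation functions converge absolutely on the whole Schottky parameter space and continue holomorphically to the whole of Teichm\"uller space. No rationality or cofiniteness condition is assumed. The formal Virasoro graph expansion of Tuite and Welby thereby becomes an analytic identity, which we extend to arbitrary primary insertions and to all surfaces, including hyperelliptic ones. The main ingredient is an optimal pointwise energy bound for vertex operators. From it we deduce that every simple unitary VOA is strongly local, as conjectured by Carpi, Kawahigashi, Longo and Weiner. We also show that unitarity cannot be omitted: for a residual set of central charges $c<1$, the partition function of the Virasoro VOA diverges at every genus $g\ge 2$.
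\end{abstract}

\maketitle

\section{Introduction}
The genus $g$ correlation functions of a vertex operator algebra (VOA) $V$ are defined by sewing $g$ handles to the Riemann sphere, and are in the first instance formal series in the sewing parameters. Building on \cite{HuT,GT}, Tuite and Welby \cite[Theorem~4.2]{TW} showed that the Virasoro $n$-point function satisfies
\begin{align}\label{eq:TW}
\calF_V(\bm{\omega,z})Z_M^{-c}=\calD_n(\bm z)\Theta_V,\qquad \Theta_V:=Z_VZ_M^{-c}.
\end{align}
Here $c$ is the central charge, $Z_V$ and $Z_M$ are the partition functions of $V$ and of the rank one Heisenberg VOA, and $\calD_n$ is a sum over graphs of differential operators in $3g-3$ locally independent periods. The identity is formal, it admits no insertions other than $\omega$, and it is unavailable at hyperelliptic surfaces of genus $g\ge3$, where no such periods exist. Following Friedan and Shenker \cite{FS}, the paper \cite{TW} closes with the question of the VOAs for which $\Theta_V$ is globally defined.

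Convergence is known for $C_2$-cofinite VOAs by work of Gui and of Gui and Zhang \cite{G,GZ}. For holomorphic VOAs, Carpi and Codogni \cite{CC} show that $\Theta_V$ is a Teichm\"uller modular form. In this paper we prove that for \emph{every} simple unitary VOA, all genus $g$ correlation functions converge throughout the Schottky parameter space and continue to all of Teichm\"uller space. We then show that \eqref{eq:TW} holds analytically, on every surface and with any primary insertions. Examples which are not $C_2$-cofinite include the Virasoro VOAs with $c\ge1$ and, more generally, the simply laced principal $W$-algebras with $c$ at least the rank \cite{KMP}.

In Section~2 we recall the Schottky uniformisation and the variational equations for the classical differentials. We enlarge the period matrix by values of these differentials at marked points, and show that the enlarged matrix supplies local coordinates at every surface.

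Section~3 contains the main new estimate. We show that the vertex operator $Y(a,1)$ of a weight $d$ vector, compressed to states of weight at most $n$, has norm $O(n^d)$. The reason is that a primary field of weight greater than $c$ cannot be pointwise positive. This reduces the estimate to the finitely many fields of weight at most $c$, for which it closes. We deduce that every simple unitary VOA is strongly local, so that it generates a conformal net. This is Conjecture~8.18 of Carpi, Kawahigashi, Longo and Weiner \cite{CKLW}. It was known for many examples \cite{CKLW,CTW}, and a recent preprint \cite{OA} constructs the net for strongly rational unitary VOAs. Henriques and Tener \cite{HT1,HT3} prove that every conformal net comes from a strongly local VOA, and give several equivalent forms of the conjecture.

In Section~4 we show that a genus zero correlation function with insertions in disjoint discs is a Hilbert--Schmidt form. For conformal nets, Henriques and Tener \cite{HT2} have constructed a genus zero functorial field theory and proved the trace class condition. Once strong locality is known, Section~4 should be regarded as a vertex operator version of their results. We include a direct proof of the statement that we need.

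In Section~5 we prove the results on genus $g$ correlation functions (Theorems~\ref{theor:conv}--\ref{theor:main}). We also show that convergence fails for some simple, self-dual VOAs of strong CFT-type, which is the class considered in \cite{TW}. We end with some remarks on what is not settled here.

\section{Differential Structures on Pointed Riemann Surfaces}
\subsection{The Schottky uniformisation}
Let $g\ge2$ and let $\Tg$ be Teichm\"uller space. Cut a marked surface along disjoint analytic curves representing the cycles $\alpha_1,\ldots,\alpha_g$. By the retrosection theorem, the result is the complement in $\Chat$ of $2g$ Jordan domains $D_{\pm a}$ with disjoint closures, and the boundaries are identified by M\"obius maps $\gamma_a$ taking the exterior of $D_a$ onto $D_{-a}$. The generators $\gamma_a$, up to simultaneous conjugation, are local holomorphic coordinates on $\Tg$. We write
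\begin{align*}
\gamma_az=w_{-a}+\frac{\rho_a}{z-w_a},\qquad a=1,\ldots,g.
\end{align*}
The Schottky parameter space $\Cg$ consists of the $(w_{\pm a},\rho_a)$ for which the $2g$ closed discs $|z-w_{\pm a}|\le|\rho_a|^{1/2}$ are disjoint. It accounts for only part of $\Tg$.

\subsection{Classical differentials and their variations}
We use the conventions of \cite{TW}. Thus $\omega(x,y)$ is the normalised bidifferential of the second kind, $s(x)$ is the projective connection in the Schottky coordinate, $\nu_a(x)=\oint_{\beta_a}\omega(x,\cdot)$ and $\tau_{ab}=\oint_{\beta_a}\nu_b$. On a form of weights $m_k$ in variables $y_k$ there acts the first order operator
\begin{align*}
\nabla(x):=\nabla_0(x)+\sum_k\Big(\Psi_2(x,y_k)\,d_{y_k}+m_k\,d_{y_k}\big(\Psi_2(x,y_k)\big)\Big).
\end{align*}
Here $\Psi_2$ is the Bers quasiform and $\nabla_0(x)$ is the associated vector field in the Schottky parameters. This is the operator $\nabla^{(\bm m)}_{\bm y}(x)$ of \cite[\S2.4]{TW}, with its labels suppressed. It obeys the Leibniz rule and \cite{TW,TW1,TW2}
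\begin{equation}\label{eq:var}
\begin{aligned}
\nabla(x)\tau_{ab}&=\nu_a(x)\nu_b(x), &
\nabla(x)\omega(y,z)&=\omega(x,y)\omega(x,z),\\
\nabla(x)\nu_a(y)&=\omega(x,y)\nu_a(x),\quad &
\tfrac16\nabla(x)s(y)&=\omega(x,y)^2-\omega_2(x,y),
\end{aligned}
\end{equation}
where $\omega_2(x,y)=\sum_\gamma d(\gamma x)^2dy^2(\gamma x-y)^{-4}$, summed over the Schottky group. The Poincar\'e series for $\Psi_2$ and $\omega_2$ converge for every Schottky group. Hence \eqref{eq:var} holds over all of $\Tg$ by analytic continuation.

\subsection{Extended period coordinates}
For $m\ge0$, let $\Tgm$ be the space of marked surfaces with distinct points $y_0,y_1,\ldots,y_m$ and a nonzero tangent vector at each point. It is a connected complex manifold of dimension $3g+2m-1$. The point $y_0$ is auxiliary. We regard a form in the $y_k$ as a function on $\Tgm$ by evaluating it on the tangent vectors. Adjoin labels $\bar0,\ldots,\bar m$ to $1,\ldots,g$ and define
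\begin{align*}
\nu_{\bar k}(x):=\omega(x,y_k),\qquad \tau_{a\bar k}:=\nu_a(y_k),\qquad
\tau_{\bar k\bar l}:=\omega(y_k,y_l)\quad(k\ne l).
\end{align*}
Period matrices extended by differentials of the second kind appear in \cite{ADC}. For all labels $\alpha,\beta$ for which the terms are defined, \eqref{eq:var} gives
\begin{align}\label{eq:extvar}
\nabla(x)\tau_{\alpha\beta}=\nu_\alpha(x)\nu_\beta(x),\qquad
\nabla(x)\nu_\alpha(z)=\omega(x,z)\nu_\alpha(x).
\end{align}

\begin{lemma}\label{lem:coords}
Take any marked surface and any distinct points $y_1,\ldots,y_m$ on it. For all but finitely many $y_0$, there is a set $\calK$ of label pairs such that $\tau_\calK:=(\tau_{\alpha\beta})_{(\alpha,\beta)\in\calK}$ are local coordinates on $\Tgm$. The vectors $\nabla(x)$ span the tangent space at such a point.
\end{lemma}
\begin{proof}
By \eqref{eq:extvar}, both claims follow if $3g+2m-1$ of the products $\nu_\alpha\nu_\beta$ are linearly independent. Let $y_0$ be a non-Weierstrass point.

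On a non-hyperelliptic surface the $\nu_a\nu_b$ span $3g-3$ dimensions by Noether's theorem, and two of the $\nu_a\nu_{\bar0}$ have independent polar parts at $y_0$. On a hyperelliptic surface the $\nu_a\nu_b$ span $2g-1$ dimensions and are invariant under the involution $\iota$. If $\nu\neq0$ is a holomorphic $1$-form, then $\nu\nu_{\bar0}$ is not invariant, since $\iota^*\nu=-\nu$ and $\nu_{\bar0}$ has a pole at $y_0$ but none at $\iota y_0$. So the $\nu_a\nu_{\bar0}$ add $g$ dimensions. In both cases we have $3g-1$ independent products which are regular away from $y_0$.

For $k\ge1$ choose $a$ with $\nu_a(y_k)\ne0$. The Wronskian of $\nu_a$ and $\nu_{\bar0}$ at $y_k$ is meromorphic in $y_0$ with a triple pole at $y_k$, so it vanishes for only finitely many $y_0$. For all other $y_0$, the products $\nu_a\nu_{\bar k}$ and $\nu_{\bar0}\nu_{\bar k}$ have independent polar parts at $y_k$ and are regular away from $y_0,y_k$. This gives the remaining $2m$ products.
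\end{proof}

\section{Unitary Vertex Operator Algebras and Energy Bounds}
\subsection{Unitary vertex operator algebras}
Until Section~\ref{subsec:div}, $V=\bigoplus_{n\ge0}V_n$ is a simple unitary VOA \cite[\S5]{CKLW}. Thus $\dim V_n<\infty$ and $V_0=\C\vac$. There is a scalar product $(\cdot|\cdot)$, antilinear in the first entry, and an antiunitary involutive automorphism $\theta$ such that $\langle u,v\rangle:=(\theta u|v)$ is the normalised invariant bilinear form. We write $X^*$ and $X^T$ for adjoints with respect to these two forms. Let $H$ be the Hilbert completion of $V$, let $H^\infty$ be the Fr\'echet space of smooth vectors for $L_0$, and let $P_n$ be the projection onto $V_0\oplus\cdots\oplus V_n$.

For $a\in V_d$ write $Y(a,z)=\sum_k a(k)z^{-k-1}=\sum_ka_kz^{-k-d}$. A primary vector $\phi$ is \emph{Hermitian} if $\phi_k^*=\phi_{-k}$. We have $L_k^*=L_k^T=L_{-k}$, and $V$ is spanned by the Virasoro descendants of Hermitian primaries. Define a sesquilinear form on $V$ and a family of seminorms by
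\begin{align*}
Y_t(a):=\sum_ka_ke^{-\im kt}=e^{\im tL_0}Y(a,1)e^{-\im tL_0},\qquad
\|a\|_n:=\|P_nY_t(a)P_n\|,\quad n\ge1.
\end{align*}
The seminorms do not depend on $t$. For $b\in V_j$ the commutator identity gives
\begin{align}\label{eq:LY}
[L_m,Y_t(b)]=e^{\im mt}\Big([L_0,Y_t(b)]+mjY_t(b)+\sum_{r\ge1}\binom{m+1}{r+1}Y_t(L_rb)\Big).
\end{align}
Since $\|(L_0-\frac n2)P_n\|\le\frac n2$, any form $X$ on $V$ satisfies
\begin{align}\label{eq:L0}
\|P_n[L_0,X]P_n\|\le n\|P_nXP_n\|.
\end{align}
The letter $C$ denotes constants which may change from line to line.

\subsection{Virasoro estimates}
For a smooth function $h=\sum_k\hat h_ke^{\im kt}$ on $S^1$ let $T(h):=\sum_k\hat h_kL_k$. We also write $L[X]:=T(h)$ for the complex vector field $X=zh\,\partial_z$, where $z=e^{\im t}$. These operators act continuously on $H^\infty$. We quote three standard facts \cite{GW,TL,FH}.
\begin{enumerate}
\item[(V1)] For real $h$, $T(h)$ is essentially self-adjoint, $e^{\im sT(h)}$ preserves $H^\infty$, and
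$\|(1+L_0)^ke^{\im sT(h)}\xi\|\le e^{C|s|}\|(1+L_0)^k\xi\|$. For each $k$, the constant is uniform for $h$ in bounded subsets of $C^\infty(S^1)$.
\item[(V2)] A smooth path $\varphi_t$ of diffeomorphisms of $S^1$, starting at the identity, is implemented by unitaries $U_t$ acting smoothly on $H^\infty$. They satisfy $U_0=1$ and $\dot U_t=L[\dot\varphi_t\circ\varphi_t^{-1}]U_t$, and $U_tL[X]U_t^*-L[\varphi_{t*}X]$ is a scalar.
\item[(V3)] Let $h>0$, let $\kappa:=2\pi/\int_0^{2\pi}h^{-1}dt$, and let $U$ implement a diffeomorphism whose angular derivative is $\varphi'=\kappa/h$. Then
\[
UT(h)U^*=\kappa L_0+\beta,\qquad -\frac{c}{48\pi}\int_0^{2\pi}\frac{h'^2}{h}\,dt\le\beta\le0.
\]
In particular $T(h)\ge\beta$.
\end{enumerate}

\begin{lemma}\label{lem:Vir}\leavevmode
\begin{enumerate}
\item[(i)] $\big\|\sum_{|k|\le n}\lambda_kL_kP_n\big\|\le Cn^2\max_k|\lambda_k|$, where $C$ depends only on $c$.
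\item[(ii)] For $b\in V_j$ and $k\ge1$ we have $\|L_{-k}b\|_n\le Cn^k\|b\|_n$, where $C$ is independent of $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h$ be a real trigonometric polynomial of degree at most $n$ with $|\hat h_k|\le(2n+1)^{-1}$. Then $|h|\le1$ and $\int h'^2\le Cn$. Applying (V3) to $2\mp h$ gives $\pm T(h)\le2L_0+Cn$. Hence $\|T(h)P_n\|\le\|P_{2n}T(h)P_{2n}\|\le Cn$. Part (i) follows by taking real and imaginary parts.

For $k=1$, part (ii) follows from $Y_0(L_{-1}b)=[L_0,Y_0(b)]-jY_0(b)$ and \eqref{eq:L0}. For $k\ge2$ we have
\[
Y_0(L_{-k}b)=\sum_{m\le-2}\binom{-m-2}{k-2}L_mY_0(b)+\sum_{m\ge-1}\binom{-m-2}{k-2}Y_0(b)L_m.
\]
Substitute $Y_0(b)L_{-1}=L_{-1}Y_0(b)-Y_0(L_{-1}b)$ and compress by $P_n$. Only the terms with $|m|\le n$ survive, and in each of them $Y_0(b)$ may be replaced by $P_nY_0(b)P_n$. Now apply (i).
\end{proof}

\subsection{A pointwise energy bound}
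Fix a nonzero Hermitian primary $\phi$ of weight $d\ge1$ and put
\[
\psi_j:=\phi_{d-j}\phi\in V_j,\qquad 0\le j\le2d-1.
\]
Then $\psi_0=\|\phi\|^2\vac$ and
\begin{align}\label{eq:phiphi}
[\phi_q,\phi_{-p}]=\sum_j\binom{q+d-1}{2d-1-j}(\psi_j)_{q-p}.
\end{align}
For $r\ge1$, the vector $L_r\psi_j=[L_r,\phi_{d-j}]\phi$ is a multiple of $\psi_{j-r}$, and is zero if $r>j$. Constants in this subsection may depend on $V$ and $\phi$, but not on the integers $n,N,K$ or on the vectors $\xi$ below.

We first record the positivity which the fields $\psi_j$ inherit from \eqref{eq:phiphi}. Fix a real Lipschitz function $F$ on $\mathbb R$, supported in $[1,8]$ and equal to $1$ on $[2,7]$. Let $\phi[K]:=\sum_pF(p/K)\phi_{-p}$.

\begin{lemma}\label{lem:pos}
There are constants $\beta_j>0$ such that, for $K\ge n\ge 1$ and $\xi\in P_nV$,
\[
K^{-2d}\|\phi[K]\xi\|^2=\sum_jK^{-j}\Big(\beta_ju_j(0)+O\Big(\frac nK\sup_t|u_j(t)|\Big)\Big),
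\]
where $u_j(t):=(\xi|Y_t(\psi_j)\xi)$.
\end{lemma}
\begin{proof}
We have $\phi_q\xi=0$ whenever $F(q/K)\ne0$. So \eqref{eq:phiphi} gives
$\|\phi[K]\xi\|^2=\sum_j\frac1{2\pi}\int_{-\pi}^\pi E_ju_j\,dt$, where
\[
E_j(t):=\Big(\sum_qF(q/K)\binom{q+d-1}{2d-1-j}e^{\im qt}\Big)\Big(\sum_pF(p/K)e^{-\im pt}\Big).
\]
The mean of $E_j$ is a Riemann sum equal to $\beta_jK^{2d-j}+O(K^{2d-j-1})$, where
\[
\beta_j=\frac1{(2d-1-j)!}\int F(s)^2s^{2d-1-j}ds>0.
\]
The first factor of $E_j$ has $L^2$ norm $O(K^{2d-j-1/2})$. The second, multiplied by $e^{\im t}-1$, has $L^2$ norm $O(K^{-1/2})$ because $F$ is Lipschitz. Hence $\int|tE_j(t)|\,dt=O(K^{2d-j-1})$. Finally, $u_j$ is a trigonometric polynomial of degree at most $n$, so $|u_j(t)-u_j(0)|\le n|t|\sup|u_j|$ by Bernstein's inequality.
\end{proof}

We test this positivity on vectors made with the operator
\[
A:=N^{-2}\sum_{N<m\le2N}L_{-m}.
\]
Note that $A^*P_n=0$ for $N\ge n$.

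\begin{lemma}\label{lem:neg}
Let $N\ge n$ and let $\xi\in P_nV$ be a unit vector. Put $\eta:=(A-\alpha)\xi$, where $0\le\alpha\le3d$, and
\[
\delta_j:=\frac nN\|\psi_j\|_n+\sum_{r=1}^jN^r\|\psi_{j-r}\|_n.
\]
\begin{enumerate}
\item[(i)] For every $j$ we have $\sup_t|(\eta|Y_t(\psi_j)\eta)|\le C(\|\psi_j\|_n+\delta_j)$.
\item[(ii)] If $\alpha=\frac32j$ then
\[
(\eta|Y_0(\psi_j)\eta)=\Big(\frac{5c}{16}-\frac{11j}6\Big)(\xi|Y_0(\psi_j)\xi)+O(\delta_j).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $Y:=Y_t(\psi_j)$ and $u:=(\xi|Y\xi)$. For $|l|,|m|\le2N$, equations \eqref{eq:LY} and \eqref{eq:L0} give
\begin{align}
(\xi|[L_m,Y]\xi)&=e^{\im mt}mj\,u+O(N\delta_j),\label{eq:one}\\
(\xi|[L_m,[Y,L_{-l}]]\xi)&=e^{\im(m-l)t}mj(lj-m)\,u+O(N^2\delta_j).\label{eq:two}
\end{align}
To obtain \eqref{eq:two}, expand the inner commutator by \eqref{eq:LY}, substitute
$[L_m,[L_0,Y]]=[L_0,[L_m,Y]]+m[L_m,Y]$, and apply \eqref{eq:LY} again. Since $A^*\xi=0$, we have
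\begin{gather*}
(A\xi|Y\xi)=(\xi|[A^*,Y]\xi),\qquad(\xi|YA\xi)=(\xi|[Y,A]\xi),\\
(A\xi|YA\xi)=(\xi|[A^*,[Y,A]]\xi)+([A^*,A]\xi|Y\xi).
\end{gather*}
The Virasoro relations give
\[
[A^*,A]=\sum_{|k|<N}\lambda_kL_k+\frac{5c}{16}+O(N^{-1}),\qquad
\lambda_k=\lambda_{-k}:=N^{-4}\sum_{m-l=k}(m+l),
\]
where $N<l,m\le2N$, the error term is a scalar, and $0\le\lambda_k\le4N^{-2}$. For $k>0$ write
$(L_{-k}\xi|Y\xi)=(\xi|[L_k,Y]\xi)+(\xi|YL_k\xi)$. The vectors $\sum_{k\ge0}\lambda_kL_k\xi$ and $\sum_{k>0}\lambda_kL_k\xi$ lie in $P_nV$, and have norm $O(n^2/N^2)$ by Lemma~\ref{lem:Vir}(i). Therefore
\[
([A^*,A]\xi|Y\xi)=\frac{5c}{16}u+\sum_{k>0}\lambda_k(\xi|[L_k,Y]\xi)+O(\delta_j).
\]
Together with \eqref{eq:one} and \eqref{eq:two}, these formulas prove (i).

Now let $t=0$. Up to $O(N^{-1})$ we have
\[
N^{-2}\sum_mm=\frac32,\qquad N^{-3}\sum_mm^2=\frac73,\qquad
\sum_{k>0}k\lambda_k=N^{-4}\sum_{m>l}(m^2-l^2)=\frac12.
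\]
Hence, up to $O(\delta_j)$,
\[
(A\xi|Y\xi)=(\xi|YA\xi)=\frac{3j}2u,\qquad
(A\xi|YA\xi)=\Big(\frac{9j^2}4-\frac{7j}3+\frac j2+\frac{5c}{16}\Big)u.
\]
Part (ii) follows on expanding $(\eta|Y\eta)$.
\end{proof}

The factor in Lemma~\ref{lem:neg}(ii) is negative when $j>c$. We now show that this prevents the fields of such weights from dominating \eqref{eq:phiphi}. Define
\[
x_j(n):=n^{-j}\|\psi_j\|_n,\qquad\Lambda(n):=\max_jx_j(n).
\]

\begin{proposition}\label{prop:light}
$\Lambda(n)\le C\max_{j\le c}x_j(n)$ for all $n\ge1$.
\end{proposition}
\begin{proof}
Suppose not. Since $x_0(n)=\|\phi\|^2>0$, there is a sequence $n\to\infty$ along which every ratio $x_i/\Lambda$ converges, with limit zero for $i\le c$. One of the limits equals $1$. Let $j$ be the least index with a nonzero limit, so that $j>c$.

The numerical radius of an operator is at least half its norm. Passing to a subsequence, we may therefore choose unit vectors $\xi\in P_nV$ such that
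\[
n^{-j}\Lambda^{-1}(\xi|Y_0(\psi_j)\xi)\longrightarrow u\ne0.
\]
Apply Lemma~\ref{lem:pos} to $\xi$ with $K=\mu n$, for a fixed positive integer $\mu$, and multiply by $\mu^j/\Lambda$. The left side is nonnegative. On the right, the terms of index $i<j$ tend to zero as $n\to\infty$. The terms of index $i>j$, and the error term of index $j$, are $O(1/\mu)$. Letting $n\to\infty$ and then $\mu\to\infty$ shows that $u$ is real and positive.

Next fix integers $\lambda\ge1$ and $\mu\ge3\lambda$. Put $N=\lambda n$, $K=\mu n$ and $\eta=(A-\frac32j)\xi\in P_{3N}V$. By Lemma~\ref{lem:neg}(i),
\[
n^{-i}\Lambda^{-1}\sup_t|(\eta|Y_t(\psi_i)\eta)|\le C_\lambda\max_{l\le i}x_l/\Lambda.
\]
This is bounded for all $i$ and tends to zero for $i<j$. The minimality of $j$ also gives $n^{-j}\Lambda^{-1}\delta_j\le1/\lambda+o(1)$. Apply Lemma~\ref{lem:pos} to $\eta$, with $3N$ in place of $n$, and multiply by $\mu^j/\Lambda$. Letting $n\to\infty$ and using Lemma~\ref{lem:neg}(ii), we find
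\[
\beta_j\Big(\frac{5c}{16}-\frac{11j}6\Big)u\ \ge\ -\frac C\lambda-\frac{C_\lambda}\mu,
\]
with $C$ independent of $\lambda$ and $\mu$. Let $\mu\to\infty$ and then $\lambda\to\infty$. This contradicts $u>0$ and $j>c$.
\end{proof}

\begin{theorem}\label{theor:energy}
Let $V$ be a simple unitary VOA. For each $a\in V_d$ there is a constant $C_a$ such that
\[
\|P_nY(a,1)P_n\|\le C_an^d,\qquad n\ge1.
\]
\end{theorem}
\begin{proof}
Let $\phi$ be as above and take $N=3n$. By \eqref{eq:LY},
\[
P_nA^*Y_0(\phi)P_n=P_n\Big(N^{-1}[L_0,Y_0(\phi)]+d\sigma Y_0(\phi)\Big)P_n,\qquad
\sigma:=N^{-2}\sum_{N<m\le2N}m\ge\frac32.
\]
By \eqref{eq:L0}, this operator has norm at least $\|\phi\|_n$. The range of $AP_n$ has weights in $(3n,7n]$, so only the modes $\phi_{-p}$ with $2n<p\le7n$ contribute on the left. The left side is therefore $P_nA^*\phi[n]P_n$. Lemma~\ref{lem:Vir}(i) gives $\|AP_n\|\le C$, and Lemma~\ref{lem:pos} gives $\|\phi[n]P_n\|^2\le Cn^{2d}\Lambda(n)$. Thus
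\begin{align}\label{eq:square}
\big(n^{-d}\|\phi\|_n\big)^2\le C\Lambda(n).
\end{align}

Choose a homogeneous Hermitian basis, containing $\vac$, for the primaries of weight at most $c$. It is finite. Let $B(n)\ge1$ be the maximum of $n^{-\wt(b)}\|b\|_n$ over this basis. By Lemma~\ref{lem:Vir}(ii) we have $x_j(n)\le CB(n)$ for $j\le c$. Proposition~\ref{prop:light} and \eqref{eq:square} now give
\[
\big(n^{-d}\|\phi\|_n\big)^2\le C_\phi B(n)
\]
for every Hermitian primary $\phi$. Taking the maximum over the chosen basis gives $B(n)^2\le CB(n)$, so $B$ is bounded. The theorem follows for all primaries, and then for their descendants by Lemma~\ref{lem:Vir}(ii).
\end{proof}

\begin{remark}
The exponent is optimal. For a unit quasiprimary $a\in V_d$ with $d\ge1$, we have $\|P_nY(a,1)\vac\|^2=\sum_{k\le n-d}\binom{2d+k-1}k$, which is of order $n^{2d}$. Virasoro commutators are used to compare the modes of a primary field in \cite{CTW,CT}. A distinction between light and heavy fields, at a weight proportional to $c$, is familiar from the Virasoro bootstrap \cite{CGMP}.
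\end{remark}

\subsection{Strong locality}
Theorem~\ref{theor:energy} gives $\|a_kP_n\|\le C_a(n+|k|)^d$, so $V$ is energy-bounded in the sense of \cite[\S6]{CKLW}. We recall some consequences proved there. The smeared fields $Y(a,f):=\sum_k\hat f_ka_k$, for $f\in C^\infty(S^1)$, are closable and act continuously on the common core $H^\infty$. They commute there when their supports are disjoint. If $\phi\in V_d$ is primary and $U$ implements $\varphi$, then
\begin{align}\label{eq:cov}
UY(\phi,f)U^*=Y(\phi,\widetilde f),\qquad\widetilde f\circ\varphi=(\varphi')^{d-1}f.
\end{align}
For an interval $I\subset S^1$, let $\calA(I)$ be the von Neumann algebra generated by the closed smeared fields supported in $I$. This family is M\"obius covariant. $V$ is called \emph{strongly local} if $\calA(I)$ commutes with $\calA(I')$, where $I'$ is the complementary interval. In that case $\calA$ is a diffeomorphism covariant conformal net.

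\begin{theorem}\label{theor:local}
Every simple unitary VOA is strongly local.
\end{theorem}
The passage from global to local bounds by means of (V3) is due to Carpi, Tanimoto and Weiner \cite{CTW}, who start from a different global bound. The operators $X$ below are akin to Tener's bounded localised vertex operators \cite{Te}.
\begin{proof}
Put $\calN(I):=\calA(I)\cap\calA(I')'$. This family is increasing in $I$, local and M\"obius covariant. We show that $\vac$ is cyclic for it.

For real $h$ define
\[
R(h):=e^{-T(h)^2}=\frac1{\sqrt{4\pi}}\int e^{-s^2/4}e^{\im sT(h)}ds.
\]
By (V1) and Duhamel's formula, $R(h)$ preserves $H^\infty$, and $h\mapsto R(h)\xi$ is continuous into $H^\infty$ for $\xi\in H^\infty$. Suppose $h$ is supported in $I$. Differentiating in $s$ shows that $e^{\im sT(h)}$ commutes on $H^\infty$ with the fields supported in $I'$. Hence $e^{\im sT(h)}$ and $R(h)$ lie in $\calN(I)$.

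Let $\phi\in V_d$ be a Hermitian primary. Let $f,p$ be real smooth functions supported in $I$, with $p$ nowhere zero on the support of $f$. We claim that
\[
X:=R(p^2)Y(\phi,f)R(p^2)
\]
is bounded. Apply (V3) to $h=p^2+\varepsilon$, for $0<\varepsilon\le1$. Since $h'^2/h\le4p'^2$ and $\kappa\le\max h$, both $|\beta|$ and $\kappa$ are bounded above independently of $\varepsilon$. By \eqref{eq:cov}, $R(h)Y(\phi,f)R(h)$ is unitarily equivalent to
\begin{align}\label{eq:sandwich}
e^{-(\kappa L_0+\beta)^2}\,Y(\phi,\widetilde f)\,e^{-(\kappa L_0+\beta)^2},
\qquad\text{where}\quad\int|\widetilde f|=\kappa^d\int h^{-d}|f|\le C\kappa^d.
\end{align}
Let $Q_i$ be the spectral projection of $\kappa L_0$ for $[i,i+1)$. Theorem~\ref{theor:energy} gives $\|Q_iY_t(\phi)Q_l\|\le C\kappa^{-d}(1+i+l)^d$. On integrating against $\widetilde f$, the powers of $\kappa$ cancel:
\[
\|Q_iY(\phi,\widetilde f)Q_l\|\le C(1+i+l)^d.
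\]
Also $\|e^{-(\kappa L_0+\beta)^2}Q_i\|\le Ce^{-i}$. Summing over $i$ and $l$ bounds \eqref{eq:sandwich} uniformly in $\varepsilon$. The claim follows as $\varepsilon\to0$.

The bounded extension of $X$ is self-adjoint, preserves $H^\infty$, and commutes on this core with the fields supported in $I'$. So $X\in\calA(I')'$. A unitary in $\calA(I)'$ commutes with $R(p^2)$ and with the closure of $Y(\phi,f)$, and hence with $X$. Thus $X\in\calN(I)$.

Let $H_0$ be the closed subspace generated from $\vac$ by the algebras $\calN(I)$. Its projection commutes with rotations and with $e^{\im sT(h)}$ for all localised real $h$. By a partition of unity, it commutes with every $L_k$ on $V$. Replacing $p$ by $sp$ and letting $s\to0$, we find $Y(\phi,f)\vac\in H_0$. Choosing $\hat f_{-d}\ne0$ gives $\phi\in H_0$. Hence $H_0=H$.

So $\calN$ is a local M\"obius covariant net with positive energy and cyclic vacuum. Every such net satisfies Haag duality $\calN(I)=\calN(I')'$ \cite{GF}. Since $\calN(I')\subset\calA(I)'$, we obtain $\calN(I)\supset\calA(I)$. Therefore $\calA=\calN$ is local.
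\end{proof}

\begin{corollary}\label{cor:W}
Let $I_1,\ldots,I_k$ be intervals with disjoint closures. There is a bounded map $W:H\to H^{\otimes k}$ with $\langle\vac^{\otimes k},W\vac\rangle=1$ such that
\begin{align}\label{eq:W}
\langle\eta_1\otimes\cdots\otimes\eta_k,WY(a,f)\xi\rangle
=\langle\eta_1\otimes\cdots\otimes Y(a,f)^T\eta_j\otimes\cdots\otimes\eta_k,W\xi\rangle
\end{align}
for all $\xi,\eta_i\in H^\infty$, all $a\in V$ and all $f$ supported in $I_j$.
\end{corollary}
\begin{proof}
Every diffeomorphism covariant conformal net has the split property \cite{MTW}. By induction on $k$, the algebra $\bigvee_j\calA(I_j)$ is therefore naturally isomorphic to the spatial tensor product of the $\calA(I_j)$. By the Reeh--Schlieder theorem, both algebras have cyclic and separating vectors. So the isomorphism is implemented by a unitary $W_0:H\to H^{\otimes k}$. The same theorem provides $x_j\in\calA(I_j')$ such that $W:=(x_1\otimes\cdots\otimes x_k)W_0$ has the stated normalisation. $W$ intertwines the two actions of $\calA(I_j)$. Hence it intertwines the affiliated closed operators, which gives \eqref{eq:W}.
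\end{proof}

\section{Genus Zero Correlation Functions}
\subsection{Insertions in local coordinates}
Let $\DD$ be the open unit disc and let $J(z):=1/z$. A \emph{chart} is an invertible holomorphic germ $f:(\C,0)\to\Chat$, with \emph{centre} $f(0)$. A \emph{disc} is a chart which is univalent on a neighbourhood of $\DDbar$. Discs are \emph{disjoint} if the images of $\DDbar$ are disjoint, and nearness of discs refers to uniform convergence on a neighbourhood of $\DDbar$.

Charts with centre $0$ act on $V$ by the representation $\pi$ which integrates $z^{n+1}\partial_z\mapsto L_n$, $n\ge0$. To insert $v$ in the chart $f$ means to insert $\pi(f-f(0))v$ at $f(0)$. For charts with distinct finite centres, let $\Phi(\bm{v,f})\in\prod_nV_n$ be the product of the corresponding vertex operators applied to $\vac$, continued rationally in the centres. Its vacuum coefficient $\Zzero(\bm{v,f})$ is the genus zero correlation function. This is M\"obius invariant, and so is defined for all charts in $\Chat$ with distinct centres. A point $z$ in place of a chart stands for the chart $\zeta\mapsto z+\zeta$.

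If the centres $z_i$ lie in $\DD$, then $\Phi(\bm{v,f})$ lies in $H^\infty$ and depends holomorphically on the charts. Indeed, after multiplication by a power of $\prod_{i<j}(z_i-z_j)$, it is a power series in $\bm z$ whose coefficients have weights growing linearly with the degree. The Gram series of these coefficients is the expansion of a rational correlation function with poles only at $z_i\bar z_j=1$, and Cauchy's estimates apply.

We use the standard associativity and coordinate change formulas \cite{FHL,H} in the following form. Let the charts $\bm f$ have centres in $\DD$. Then
\begin{align}
\Zzero(u,f_0;\bm{v,f})&=\langle\Phi(u,Jf_0),\Phi(\bm{v,f})\rangle,\qquad|f_0(0)|>1,\label{eq:pair}\\
\Zzero(\bm v,F\bm f;\ldots)&=\Zzero(\Phi(\bm{v,f}),F;\ldots).\label{eq:comp}
\end{align}
In \eqref{eq:comp}, $F$ is a disc, the remaining centres lie outside $F(\DDbar)$, and the right side is summed over homogeneous components.

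Lastly, suppose that $f_t(0)\in\DD$ and $\dot f_t=X_t\circ f_t$, where $X_t$ is holomorphic in $\DD$ and smooth on $\DDbar$. Then
\begin{align}\label{eq:flow}
\partial_t\Phi(v,f_t)=L[X_t]\Phi(v,f_t).
\end{align}
For polynomial $X_t$ this follows from $\Phi(v,f)=e^{f(0)L_{-1}}\pi(f-f(0))v$, and the general case follows by continuity.

\subsection{Moving a contour}
The first lemma is a form of the boundedness of annulus operators \cite{N}.

\begin{lemma}\label{lem:annulus}
If $f$ is a disc with $f(\DDbar)\subset\DD$, then $\|\Phi(v,f)\|\le C\|v\|$, with $C$ locally uniform in $f$.
\end{lemma}
\begin{proof}
Foliate the annulus $\DDbar\setminus f(\DD)$ by the level curves of its harmonic measure. Choose a smooth family of Riemann maps $F_t$ onto their interiors, with $F_0=f$ and $F_1=\mathrm{id}$. The curves move outwards, so $h_t:=\operatorname{Re}(\dot F_t/zF_t')>0$ on $S^1$. Put $\xi_t:=\Phi(v,F_t^{-1}f)$, so that $\xi_0=v$ and $\xi_1=\Phi(v,f)$. By \eqref{eq:flow} and (V3),
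\[
\partial_t\|\xi_t\|^2=-2(\xi_t|T(h_t)\xi_t)\le C\|\xi_t\|^2,
\]
which gives the bound. For $\widetilde f$ near $f$, use the family $F_t+(1-t)(\widetilde f-f)$.
\end{proof}

Let $\sigma_t:S^1\to\C\setminus\{0\}$, for $0\le t\le1$, be a smooth family of embeddings with $\sigma_0=\mathrm{id}$. Let $X_t:=(\dot\sigma_t/\partial_z\sigma_t)\,\partial_z$. Let $F_t^+$ and $F_t^-$ be the Riemann maps onto the interiors of $\sigma_t$ and $J\sigma_tJ$, fixing $0$ with positive derivative. They are smooth in $(t,z)$ up to the boundary.

\begin{lemma}\label{lem:move}
There are nonzero multiples $U_t^\pm$ of unitaries, depending only on the family $\sigma_t$ and with $U_0^\pm=1$, such that
\[
\Phi_t^+(v,f):=U_t^+\Phi\big(v,(F_t^+)^{-1}f\big),\qquad
\Phi_t^-(v,f):=U_t^-\Phi\big(v,(F_t^-)^{-1}Jf\big)
\]
satisfy
\[
\partial_t\Phi_t^+=-L[X_t]\Phi_t^+,\qquad\partial_t\Phi_t^-=L[X_t]^T\Phi_t^-.
\]
Here $f$ is any fixed chart whose centre is inside $\sigma_t$ for $\Phi^+_t$, and outside $\sigma_t$ for $\Phi^-_t$.
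\end{lemma}
\begin{proof}
Write $F_t=F_t^+$ and let $U_t$ implement $\varphi_t:=\sigma_t^{-1}F_t|_{S^1}$. Differentiating $\sigma_t\varphi_t=F_t$ gives
\[
\dot\varphi_t\circ\varphi_t^{-1}-\varphi_{t*}\big((\dot F_t/F_t')\partial_z\big)=-X_t.
\]
By (V2) and \eqref{eq:flow}, $U_t\Phi(v,F_t^{-1}f)$ satisfies the first equation up to a scalar term independent of $v$ and $f$. We absorb this term by rescaling $U_t$. The second equation is the first one for the family $J\sigma_tJ$, since $L[J_*X]=-L[X]^T$.
\end{proof}

\begin{corollary}\label{cor:S}
Let $f_+,f_-$ be discs parametrising the two sides of an analytic Jordan curve. Then $\Zzero(u,f_+;v,f_-)=\langle u,Sv\rangle$ for a bounded invertible operator $S$ on $H$.
\end{corollary}
\begin{proof}
We may assume that $f_+(0)=0$ and $f_-(0)=\infty$. Choose $\sigma_t$ ending at the given curve. By Lemma~\ref{lem:move}, $\langle\Phi_t^+(u,f_+),\Phi_t^-(v,f_-)\rangle$ is constant. At $t=0$ it is the correlation function, by \eqref{eq:pair}. At $t=1$ the charts $(F_1^+)^{-1}f_+$ and $(F_1^-)^{-1}Jf_-$ are rotations. So $S$ is a nonzero multiple of a unitary.
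\end{proof}

\subsection{A Hilbert--Schmidt estimate}
From now on, sums over $b$ or $b_j$ run over a homogeneous orthonormal basis of $\theta$-fixed vectors. Such a basis is self-dual for $\langle\cdot,\cdot\rangle$. For the use of rotation averaging in this context, see \cite{HT2} and \cite[Appendix~A]{X}.

\begin{theorem}\label{theor:HS}
For disjoint discs $f_1,\ldots,f_k$ we have
\[
\sum_{b_1,\ldots,b_k}\big|\Zzero(b_1,f_1;\ldots;b_k,f_k)\big|^2\le C,
\]
with $C$ locally uniform in the discs.
\end{theorem}
\begin{proof}
After a M\"obius map, the closed discs lie in $\DD\setminus\{0\}$. Fix $I_j$ and $W$ as in Corollary~\ref{cor:W}. We first prove the estimate for the multilinear form
\begin{align}\label{eq:Gform}
\bm v\longmapsto\langle\vac^{\otimes k},W\Phi(\bm{v,f})\rangle.
\end{align}

Join each disc $f_j(\DDbar)$ to $I_j$ by an arc in $\DDbar\setminus\{0\}$, keeping the $k$ resulting sets disjoint. Push part of $I_j$ inwards, through a small neighbourhood of the $j$th set, until it has passed over the disc. This gives families $\sigma_{j,t}$ with values in $\DDbar\setminus\{0\}$ and with $X_{j,t}$ supported in $I_j$. The exterior $R_j\subset\C$ of $\sigma_{j,1}$ is connected, contains $f_j(\DDbar)$ and $\{|z|>1\}$, and meets $S^1$ only inside $I_j$. The sets $R_j\cap\DDbar$ are disjoint. Performing all the pushes at once gives a family $\sigma_t$ with $X_t=\sum_jX_{j,t}$.

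Fix $v_j\in V$ and let $f_j^z$ be the translate of $f_j$ with centre $z_j$. When all $|z_j|>1$, define
\[
G_t(\bm z):=\Big\langle\bigotimes_j\Phi_{j,t}^-(v_j,f_j^z),\,WU_t^+\vac\Big\rangle,
\]
where $\Phi_{j,t}^-$ refers to $\sigma_{j,t}$ and $U_t^+$ refers to $\sigma_t$. Lemma~\ref{lem:move} and \eqref{eq:W} show that $\partial_tG_t=0$. Thus $G_0=G_1$ in this region. The formula for $G_1$ defines a holomorphic function on all of $\prod_jR_j$.

We extend $G_0$ to $\prod_j(R_j\setminus S^1)$ as $\langle\bigotimes_j\eta_j,W\xi\rangle$. Here $\eta_j=\Phi(v_j,Jf_j^z)$ if $|z_j|>1$ and $\eta_j=\vac$ otherwise, while $\xi$ is the vector $\Phi$ formed from the insertions with $|z_j|<1$. Fix all the variables except $z_j$. Let $\xi'$ be formed from the other interior insertions, and put $a=\pi(f_j-f_j(0))v_j$. Just inside and just outside $S^1$, the function $G_0$ is given respectively by
\[
\sum_n\langle\cdots\otimes\vac\otimes\cdots,Wa(n)\xi'\rangle z_j^{-n-1},\qquad
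\sum_n\langle\cdots\otimes a(n)^T\vac\otimes\cdots,W\xi'\rangle z_j^{-n-1}.
\]
The coefficients grow at most polynomially, so both series have distributional boundary values. These agree on $I_j$ by \eqref{eq:W}. By the one-variable edge of the wedge theorem, $G_0$ is holomorphic in $z_j$ throughout $R_j$.

Continuing one variable at a time, we conclude that $G_0=G_1$ on $\prod_j(R_j\setminus S^1)$. At $z_j=f_j(0)$ this reads
\[
\langle\vac^{\otimes k},W\Phi(\bm{v,f})\rangle=\langle B_1v_1\otimes\cdots\otimes B_kv_k,\,WU_1^+\vac\rangle,
\qquad B_j:=\Phi_{j,1}^-(\,\cdot\,,f_j).
\]
Each $B_j$ is bounded by Lemma~\ref{lem:annulus}. So \eqref{eq:Gform} is given by pairing with a vector in $H^{\otimes k}$, that is, it is Hilbert--Schmidt. The same families $\sigma_{j,t}$ serve for all nearby discs, so the bound is locally uniform.

By compactness, the bound is uniform over the rotated configurations $e^{\im s}\bm f$. Since $\Phi(\bm v,e^{\im s}\bm f)=e^{\im sL_0}\Phi(\bm{v,f})$, the average of \eqref{eq:Gform} over $s$ is $\Zzero(\bm{v,f})$. The result follows.
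\end{proof}

Thus $\Zzero(\,\cdot\,,\bm f)$ extends continuously to vectors in $H$ when the discs are disjoint.

\begin{corollary}\label{cor:trace}
The operator $r^{L_0}$ is trace class for $0<r<1$. So is $u\mapsto\Phi(u,f;\bm{v,f})$, for a disc $f$ with $f(\DDbar)\subset\DD$ and fixed insertions $\bm{v,f}$ centred in $\DD\setminus f(\DDbar)$.
\end{corollary}
\begin{proof}
The discs $rz$ and $J(rz)$ give $\sum_n r^{4n}\dim V_n<\infty$. For the second operator, adjoin the disc $J$ and use \eqref{eq:pair} to see that it is bounded. The same holds with $f(z/r)$ in place of $f(z)$, for some $r<1$. Hence the operator is a bounded operator times $r^{L_0}$.
\end{proof}

\section{Genus $g$ Virasoro Correlation Functions}
\subsection{Convergence on the Schottky parameter space}
The genus $g$ correlation function of \cite{TW,TW1} is the series
\begin{align}\label{eq:Zg}
Z_V(\bm{v,z}):=\sum_{b_1,\ldots,b_g}\prod_a\rho_a^{\wt(b_a)}\,
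\Zzero(\bm{v,z};b_1,w_1;b_1,w_{-1};\ldots;b_g,w_g;b_g,w_{-g}).
\end{align}
The associated form is $\calF_V(\bm{v,z}):=Z_V(\bm{v,z})\prod_idz_i^{\wt(v_i)}$. The partition function $Z_V$ is the case with no insertions.

\begin{theorem}\label{theor:conv}
Let $V$ be a simple unitary VOA. For all $v_i\in V$, the series \eqref{eq:Zg} converges absolutely and locally uniformly, for $(w_{\pm a},\rho_a)\in\Cg$ and distinct points $z_i$ outside the $2g$ closed sewing discs.
\end{theorem}
\begin{proof}
Choose $r_a>|\rho_a|^{1/2}$ so that the discs $w_{\pm a}+r_az$, together with small discs about the $z_i$, are disjoint. By Theorem~\ref{theor:HS}, the general term of \eqref{eq:Zg} is locally uniformly bounded by $C\prod_a(|\rho_a|/r_a^2)^{\wt(b_a)}$. This is summable by Corollary~\ref{cor:trace}.
\end{proof}

\subsection{Continuation to Teichm\"uller space}
\begin{theorem}\label{theor:Teich}
Let $V$ be a simple unitary VOA. Then $Z_V$ continues to a holomorphic function on all of $\Tg$. More generally, each correlation function continues to a single-valued holomorphic function of a point of $\Tg$ and of insertion charts with distinct centres on the surface.
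\end{theorem}
\begin{proof}
Cut the surface as in Section~2.1, along curves which avoid the insertion points. Lift the insertion charts $\bm f$ to the complement of the $D_{\pm a}$, and choose discs $F_{\pm a}$ parametrising $D_{\pm a}$. The discs $\gamma_aF_a$ and $F_{-a}$ parametrise the two sides of one curve. So Corollary~\ref{cor:S} gives invertible operators $S_a$ with $\Zzero(u,\gamma_aF_a;v,F_{-a})=\langle u,S_av\rangle$. Define
\begin{align}\label{eq:general}
\sum_{b_1,\ldots,b_g}\Zzero\big(\bm{v,f};b_1,F_1;S_1^{-1}b_1,F_{-1};\ldots;b_g,F_g;S_g^{-1}b_g,F_{-g}\big).
\end{align}
Enlarging the discs $F_a$ slightly and applying Theorem~\ref{theor:HS} bounds the general term by $C\prod_ar^{\wt(b_a)}$, for some $r<1$. Hence \eqref{eq:general} converges absolutely. It is M\"obius invariant. For $F_{\pm a}(z)=w_{\pm a}+\rho_a^{1/2}z$ we have $\gamma_aF_a=F_{-a}J$ and $S_a=1$, so we recover \eqref{eq:Zg}.

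Now vary the generators $\gamma_a$ and the insertion charts, keeping $F_a$ and $\gamma_a^{-1}F_{-a}$ fixed. Then $S_a$ is constant by M\"obius invariance, and the above bound is locally uniform. So \eqref{eq:general} is holomorphic in these parameters.

It remains to show that \eqref{eq:general} does not depend on the choices made. Move the $a$th curve slightly to one side, so that $\overline{D_a}\subset D_a'$ and $\overline{D'_{-a}}\subset D_{-a}$. Choose any parametrisations $F'_{\pm a}$, with corresponding operator $S_a'$. The annulus between the two curves may contain insertions. Define
\[
Eu:=\Phi\big(u,(F_a')^{-1}F_a;\ldots\big),\qquad E'v:=\Phi\big(v,F_{-a}^{-1}F'_{-a};\ldots\big),
\]
where the dots denote these insertions, transported by $(F_a')^{-1}$ and by $F_{-a}^{-1}\gamma_a$ respectively. Both operators are trace class by Corollary~\ref{cor:trace}. Two applications of \eqref{eq:comp} give
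\[
\langle Eu,S_a'v\rangle=\Zzero(u,\gamma_aF_a;\ldots;v,F'_{-a})=\langle u,S_aE'v\rangle.
\]
Hence $S_a^{-1}E^T=E'(S_a')^{-1}$. Let $Q(u,v)$ be the bounded bilinear form obtained by inserting $u$ in $F_a'$ and $v$ in $F_{-a}$, keeping the insertions outside the annulus, and summing over the other handles. By \eqref{eq:comp}, the old and new values of \eqref{eq:general} are the first and last members of
\[
\sum_bQ(Eb,S_a^{-1}b)=\sum_bQ(b,S_a^{-1}E^Tb)=\sum_bQ\big(b,E'(S_a')^{-1}b\big).
\]
They are therefore equal. Any two sufficiently close curves can both be compared in this way with a third curve lying to one side. Any two isotopic systems of analytic curves are joined by finitely many such small changes. This completes the proof.
\end{proof}

The rank one Heisenberg VOA $M$ is unitary, so $Z_M$ is holomorphic on $\Tg$. It satisfies \cite{TW1}
\begin{align}\label{eq:ZM}
\nabla(x)Z_M=\tfrac1{12}s(x)Z_M.
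\end{align}
By Lemma~\ref{lem:coords}, this locally expresses $dZ_M$ as a holomorphic $1$-form times $Z_M$. Since $Z_M$ is not identically zero, it has no zeros. As $\Tg$ is simply connected, we may fix a branch of $Z_M^{-c}$.

\begin{corollary}\label{cor:Theta}
For every simple unitary VOA, $\Theta_V=Z_VZ_M^{-c}$ is holomorphic on $\Tg$.
\end{corollary}

\subsection{Virasoro graphs with primary insertions}
An order $n$ Virasoro graph is the directed graph of an injective partial map of $\{z_1,\ldots,z_n\}$ to itself \cite{HuT}. Its components are cycles and chains, an isolated vertex being a chain whose two ends coincide. Give a loop at $z_i$ the weight $\mathcal E(z_i,z_i):=\frac16s(z_i)$, and any other edge the weight $\mathcal E(z_i,z_j):=\omega(z_i,z_j)$.

Let $\tau_\calK$ be local coordinates on $\Tgm$ as in Lemma~\ref{lem:coords}, with partial derivatives $\partial_{\alpha\beta}$. Suppose that a graph has $\ell$ cycles and $r$ chains, the $i$th chain running from $x_i$ to $x_i'$. Its weight is
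\[
\Big(\frac c2\Big)^\ell\prod_{\text{edges}}\mathcal E(z_i,z_j)
\sum_{(\alpha_1,\beta_1),\ldots,(\alpha_r,\beta_r)\in\calK}\
\prod_{i=1}^r\nu_{\alpha_i}(x_i)\nu_{\beta_i}(x_i')\;
\partial_{\alpha_1\beta_1}\cdots\partial_{\alpha_r\beta_r}.
\]
Let $\calD_n(\bm z)$ be the sum of the weights of all order $n$ graphs, with $\calD_0=1$. These are the weights of \cite{TW}, except that the labels now run over the extended period matrix.

\begin{theorem}\label{theor:main}
Let $V$ be a simple unitary VOA, let $g\ge2$ and $m\ge0$, and let $v_1,\ldots,v_m$ be primary vectors. Then $\Theta_V(\bm{v,y}):=\calF_V(\bm{v,y})Z_M^{-c}$ is holomorphic on $\Tgm$, and
\begin{align}\label{eq:main}
\calF_V(\bm{\omega,z};\bm{v,y})\,Z_M^{-c}=\calD_n(\bm z)\,\Theta_V(\bm{v,y})
\end{align}
for all $n\ge0$, wherever $\tau_\calK$ are local coordinates. In particular, for suitable $y_0$ and $\calK$, the identity holds at every marked surface and for all distinct insertion points.
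\end{theorem}
\begin{proof}
Let $G_n(\bm z)$ denote the left side. Genus $g$ Zhu recursion for the vector $\omega$ (see \cite{TW1} and \cite[Theorem~3.1 and \S4.1]{TW}) gives the Ward identity
\[
\calF_V(\omega,x;\bm{\omega,z};\bm{v,y})=\nabla(x)\calF_V(\bm{\omega,z};\bm{v,y})
+\frac c2\sum_{k=1}^n\omega_2(x,z_k)\calF_V(\ldots;\widehat{\omega,z_k};\ldots;\bm{v,y}).
\]
The caret denotes omission. No further terms arise at the $y_k$, because the $v_k$ are primary. By Theorem~\ref{theor:conv} this identity of series holds analytically for small $\rho_a$, and by Theorem~\ref{theor:Teich} it then holds everywhere. Using \eqref{eq:ZM} we obtain
\begin{align}\label{eq:rec}
G_{n+1}(\bm z,x)=\Big(\nabla(x)+\frac c{12}s(x)\Big)G_n(\bm z)
+\frac c2\sum_{k=1}^n\omega_2(x,z_k)G_{n-1}(\ldots,\widehat{z_k},\ldots).
\end{align}

We now argue by induction on $n$, following \cite{TW}. The case $n=0$ is the definition of $\Theta_V(\bm{v,y})$. By \eqref{eq:extvar} and the chain rule, $\nabla(x)=\sum_\calK\nu_\alpha(x)\nu_\beta(x)\partial_{\alpha\beta}$ on functions on $\Tgm$. Substitute the graph sums for $G_n$ and $G_{n-1}$ into \eqref{eq:rec}. The Leibniz rule, \eqref{eq:var} and \eqref{eq:extvar} give the following terms.
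\begin{enumerate}
\item[(I)] The action of $\nabla(x)$ on a derivative of $\Theta_V(\bm{v,y})$ adjoins $x$ as an isolated vertex.
\item[(II)] The factor $\frac c{12}s(x)$ adjoins a loop at $x$.
\item[(III)] The action on $\omega(z_i,z_j)$ inserts $x$ into that edge. The action on the weight $\frac c{12}s(z_k)$ of a loop gives $\frac c2\omega(x,z_k)^2-\frac c2\omega_2(x,z_k)$. The first term is the weight of a $2$-cycle. The second terms, summed over all graphs and loops, cancel the last sum in \eqref{eq:rec}.
\item[(IV)] The action on $\nu_{\alpha_i}(x_i)$ or $\nu_{\beta_i}(x_i')$ attaches $x$ to the beginning or the end of the $i$th chain.
\end{enumerate}
Every order $n+1$ graph arises exactly once, according to the position of the vertex $x$. This proves \eqref{eq:main}. The last assertion follows from Lemma~\ref{lem:coords}.
\end{proof}

\begin{remark}
Let $m=0$, and suppose that the surface is non-hyperelliptic or that $g=2$. Then $\calK$ may be chosen to contain $3g-3$ ordinary periods. Since $\Theta_V$ depends only on these, \eqref{eq:main} reduces to \eqref{eq:TW}. The induction uses unitarity only for convergence, so by \cite{G} it also applies in the sewing domain to the $C_2$-cofinite VOAs of \cite{TW}. A different graph expansion, for hyperelliptic surfaces, is given by Leitner \cite{Le}.
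\end{remark}

\subsection{Divergence without unitarity}\label{subsec:div}
Let $V^c$ be the universal Virasoro VOA. It is simple, self-dual and of strong CFT-type unless $c=c_{p,q}:=1-6(p-q)^2/pq$ for coprime $p,q\ge2$. It is unitary for all $c\ge1$, where the above theorems apply. Below this threshold, small denominators can destroy convergence.

\begin{proposition}\label{prop:div}
For a residual set of real $c<1$, the VOA $V^c$ is simple and, for every $g\ge2$, its partition function converges absolutely on no nonempty open subset of $\Cg$.
\end{proposition}
\begin{proof}
Identify the spaces $V^c$ by their Poincar\'e--Birkhoff--Witt bases, so that all structure constants are polynomial in $c$. We use two facts from \cite{W}. At $c=c_{p,q}$, the radical of the invariant form is generated by a primary vector $\chi$ of weight $h=(p-1)(q-1)$. Its zero mode $\chi_0$ annihilates a nonzero primary vector only if that vector has weight
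\[
\frac{(rq-sp)^2-(p-q)^2}{4pq},\qquad 0<r<p,\quad 0<s<q.
\]
These weights are at most $(p-2)(q-2)/4<h$. So $\chi_0\chi$ is a nonzero multiple of $\chi$.

Let $a_h(c,\bm w)$ be the coefficient of $\rho_1^h\rho_2^h$ in the partition function. It is a sum of four-point functions over dual bases of $V^c_h$, and is rational in $c$ and in $\bm w=(w_{\pm1},w_{\pm2})$. We claim that it has a pole at $c_{p,q}$ for generic $\bm w$.

Choose a complement $V'_h$ to $\chi$ in weight $h$ which contains $L_{-1}V^c_{h-1}$. Let $\ell$ be the functional equal to $1$ on $\chi$, and zero on $V_h'$ and on all other weights. For $c$ near $c_{p,q}$, the invariant form is non-degenerate on $V_h'$ and on $V^c_{h-1}$. So there is a unique $\chi^c\in\chi+V_h'$ orthogonal to $V_h'$. It is quasiprimary and tends to $\chi$ as $c\to c_{p,q}$. Moreover $\langle\chi^c,\cdot\rangle=\epsilon\,\ell$, where $\epsilon:=\langle\chi^c,\chi^c\rangle\to0$.

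Moving an insertion of $\chi^c$ to infinity shows that every correlation function containing it is $O(\epsilon)$. The dual of $\chi^c$ is $\chi^c/\epsilon$. Hence the only term of $a_h$ which can be unbounded is the one with four insertions of $\chi^c$. Up to a nonzero M\"obius factor, we find
\[
\lim_{c\to c_{p,q}}\epsilon\,a_h(c,\bm w)=\ell\big(Y(\chi,x)Y(\chi,y)\chi\big),
\]
where a M\"obius map takes the four points $\bm w$ to $\infty,x,y,0$. The expansion of this rational function contains the term $\ell(\chi_0^2\chi)(xy)^{-h}\ne0$. This proves the claim.

Choose a countable dense set of $\bm w$ which are generic for all $(p,q)$. The $c_{p,q}$ are dense in $(-\infty,1)$. So for each chosen $\bm w$ and each integer $N$, the set of $c<1$ such that $N\,h!<|a_h(c,\bm w)|<\infty$ for some $h$ is open and dense. Intersect these sets and remove the points $c_{p,q}$. For $c$ in the resulting residual set, the terms $a_h(c,\bm w)(\rho_1\rho_2)^h$ are unbounded for every chosen $\bm w$ and all $\rho_1\rho_2\ne0$.
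\end{proof}

We finish by noting the limits of these results. Corollary~\ref{cor:Theta} defines $\Theta_V$ on Teichm\"uller space for every unitary $V$, and Proposition~\ref{prop:div} shows that the sewing series need not define a function at all for a general $V$ in the class of \cite{TW}. We do not assert that $\Theta_V$ descends to a Teichm\"uller modular form, as it does for holomorphic $V$ \cite{CC}. The mapping class group translates of $\Theta_V$ are now defined for all unitary $V$, and it would be interesting to know exactly when they span a finite-dimensional space. Nor do we determine which non-unitary VOAs outside the $C_2$-cofinite class have convergent partition functions.

\end{document}
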